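\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{Influential coalitions in many rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the largest coalitions that an $r$-round coin-flipping protocol can
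withstand in the full-information model, with no limit on the length of messages,
have size $\Theta(n/(\log^{(r)}n)^2)$. In particular, $\log^*n+O(1)$ is the optimal
number of rounds for flipping a coin or electing a leader when a constant fraction
of the players cheat.
\end{abstract}

\section{Introduction}

Throughout, $A$ is a finite set whose size enters none of our bounds, and $x$ is
uniform on $A^n$ unless we say otherwise. The elements of $[n]$ are \emph{players}
and its subsets are \emph{coalitions}. We write $R_p$ for the random coalition
containing each player independently with probability $p$. We use $\log$ for
$\log_2$, $\log^{(r)}$ for its $r$-fold iterate, and $\log^*n$ for the least $r$ with
$\log^{(r)}n\le1$.

For a function $f$ on $A^n$, a coalition $S$ and a value $c$, put
\[
J_S^c(f)=\Pr(\text{there is a $y$ with $y\equiv x$ off $S$ and $f(y)=c$}).
\]
For Boolean functions on the discrete cube, $J^1_S$ and $J^0_S$ are the quantities
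$J^+_S$ and $J^-_S$ studied by Kahn and Kalai \cite{KK}.

These quantities come from the collective coin flipping of Ben-Or and Linial
\cite{BL}, in which a function is a game with a single round. An \emph{$r$-round
protocol} is a map $f:(A^n)^r\to\{0,1\}$. In each round the players outside $S$
broadcast fresh uniform letters from $A$, and the members of $S$ then choose their
own letters, knowing everything said so far. The best probability with which $S$
can obtain the outcome $c$ is given by the recursion
\begin{equation}\label{rec}
J_S^c(f)=\E_x\max\{J_S^c(f(y,\cdot)):\ y\equiv x\text{ off }S\},
\end{equation}
where $f(y,\cdot)$ is the protocol left after a first round $y$, and a protocol with
no rounds has $J_S^c(f)=\mathbf 1_{\{f=c\}}$. Clearly $J^c_S(f)$ is increasing in $S$.

Let $s_\eps(n,r)$ be the least $s$ such that every $r$-round protocol, over every
$A$, admits an outcome $c$ and a coalition $S$ with $|S|\le s$ and
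$J_S^c(f)\ge1-\eps$. Russell and Zuckerman \cite{RZ} and Feige \cite{Fe} gave protocols
with $\log^*n+O(1)$ rounds that withstand $\alpha n$ players, for any fixed
$\alpha<1/2$. Whether fewer rounds will do is a long-standing question. The known
impossibility results for several rounds \cite{RSZ,FHHHZ,CGRS} all restrict the
length of the messages. Without such a restriction we know of no published proof
even that $s_\eps(n,2)=o(n)$. Our main result determines $s_\eps(n,r)$ up to a
constant factor.

\begin{thm}\label{main}
For fixed $\eps\in(0,1/2)$,
\[
s_\eps(n,r)=\Theta\!\left(\frac{n}{(\log^{(r)}n)^2}\right),
\]
uniformly over all $n$ and $r\ge1$ with $\log^{(r)}n\ge1$.
\end{thm}

\noindent
The lower bound comes from combining known protocols; what is new is the upper
bound. A \emph{leader election} protocol is defined in the same way, but takes
values in $[n]$.

\begin{cor}\label{cor}
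For all $\alpha,\eps\in(0,1/2)$ there is a $C$ such that the following hold whenever
$r\le\log^*n-C$.

{\rm(a)} In every $r$-round protocol, some coalition of at most $\alpha n$ players
obtains some fixed outcome with probability at least $1-\eps$.

{\rm(b)} In every $r$-round leader election protocol, some coalition of at most
$\alpha n$ players has one of its members elected with probability at least $1-\eps$.
\end{cor}

\noindent
Thus the protocols of \cite{RZ,Fe} are optimal up to an additive constant. Part (a) is
immediate from Theorem \ref{main}. For (b), add a round in which the leader tosses a
coin, and use (a) with $\eps/2$.

The upper bound rests on two statements about a single round. In each, the
coalition is a random set together with a set $H$ whose size is bounded
independently of $n$ and $A$. The first handles every round but the last, and is
already enough for Corollary \ref{cor}.

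\begin{thm}\label{many}
There is an absolute constant $C$ such that, for all $\eps,p\in(0,1/2)$, $M\ge2$ and
$f:A^n\to[M]$, there are $c\in[M]$ and $H\sub[n]$ with
\[
|H|\le M^{C\log(1/p)/(\eps p)}\qquad\text{and}\qquad
\E J^c_{H\cup R_p}(f)\ge1-\eps .
\]
\end{thm}

\noindent
The bound is polynomial in $M$, and this is why each round costs only one
logarithm. The second statement handles the last round and supplies the exponent
$2$ in Theorem \ref{main}.

\begin{thm}\label{two}
For each $\eps\in(0,1/2)$ there is a $C_\eps$ such that, for all $p\in(0,1/2)$ and
$f:A^n\to\{0,1\}$, there are $c\in\{0,1\}$ and $H\sub[n]$ with
\[
|H|\le\exp[C_\eps/\sqrt p\,]\qquad\text{and}\qquad
\E J^c_{H\cup R_p}(f)\ge1-\eps .
\]
\end{thm}

Both proofs begin by spending a few players on simplifying $f$, before any value
has been chosen as the target. For Theorem \ref{many} we fix coordinates so as to
\emph{minimize} the total power of a random coalition over all the values, and then
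find that one value can be forced. For Theorem \ref{two} we fix coordinates at random
so as to make the expected outcome nearly independent of the honest players.

\section{Background and perspective}

\subsubsection*{Influence}

For a balanced Boolean function on $\{0,1\}^n$, the theorem of Kahn, Kalai and Linial
\cite{KKL} gives a coalition of size $O(n/\log n)$ that can force a prescribed value
with probability $1-\eps$. In the other direction we have the following, which is the
only substantial result that we use without proof.

\begin{thm}[Ajtai and Linial \cite{AL}]\label{al}
For each $\eta>0$ there is a $b\in(0,1)$ such that, for all large $m$, some
$g:\{0,1\}^m\to\{0,1\}$ has $J^0_S(g),J^1_S(g)\le1/2+\eta$ whenever
$|S|\le bm/\log^2m$.
\end{thm}

There are two obstacles to forcing a prescribed value. The value may be too rare:
by \cite{KK,BKK}, even on the cube there are events of measure $\exp[-n^{1-c}]$ that
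are out of reach of every coalition of size $(1/2-\delta)n$. And over large alphabets
it may be \emph{vetoed}. If $A=[n]$, the event that no $x_i$ equals $1$ has
probability about $1/e$, and $o(n)$ players raise this by only $o(1)$.

Friedgut \cite{F04} conjectured that $o(n)$ players can nevertheless force \emph{one}
of the two values of a Boolean function. Chattopadhyay and Gurumukhani \cite{CG}
recently proved this, showing $s_\eps(n,1)=O(n/\sqrt{\log n})$, and the bound was
improved to $O(n/\log n)$ in \cite{F26}.

\subsubsection*{Rounds}

For $A=\{0,1\}$, Russell, Saks and Zuckerman \cite{RSZ} showed that
$O(n/\log^{(2r-1)}n)$ players can control any $r$-round protocol. Chattopadhyay,
Gurumukhani, Ringach and Servedio \cite{CGRS} improved this to $O(n/\log^{(r)}n)$.
They also proved the conclusions of Corollary \ref{cor} for protocols whose messages
in round $i$ have at most $(\log^{(i)}n)^{0.99}$ bits. These arguments steer an early
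round into a prescribed event, namely that the later rounds are vulnerable to a
chosen coalition. Vetoes rule this out when messages are long.

We keep from \cite{RSZ,CGRS} the division of a coalition into a random part and a
small exceptional part. The idea of replacing a prescribed event by some value of a
function with a larger range appears in the work of Filmus, Hambardzumyan, Hatami,
Hatami and Zuckerman \cite{FHHHZ} on biased one-bit messages.

\subsubsection*{Tools}

Lemma \ref{global} is a version of the global hypercontractivity of Keevash, Lifshitz,
Long and Minzer \cite{KLLM}, a descendant of Bourgain's theorem \cite{Bo}; we include
a short proof. In Section \ref{s:two}, the passage to binary digits is from
\cite{BKKKL,F04}, and the perturbation by atoms at $0$ and $1$ is the one used in
\cite{F26}. The extraction of a log-Sobolev inequality from an extremal measure is in
the spirit of Rothaus \cite{Ro}, and our use of that inequality follows Falik and
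Samorodnitsky \cite{FS}.

\subsubsection*{A problem}

The reduction used for Corollary \ref{cor}(b) costs a round, so the following is
still open.

\begin{question}
For fixed $r$, what is the order of the largest coalition against which an $r$-round
protocol can elect an honest leader with probability at least $1/2$?
\end{question}

\section{Rounds}

Here we derive Theorem \ref{main} from Theorems \ref{many} and \ref{two}. Constants in
this section may depend on $\eps$, and $t=\log^{(r)}n$.

\mn
\emph{Proof of Theorem} \ref{main}, \emph{upper bound.}
Since $s_\eps(n,r)\le n$, we may assume that $t$ exceeds a suitable constant. Let
$t_1=t$ and $t_{k+1}=2^{t_k}$, so that $t_{r+1}=n$. Set $p=(a/t)^2$ and
\[
p_k=p/2^k,\qquad \eps_k=\eps/2^{k+1},\qquad h_k=t_{k+1}^{1/8},\qquad
m_k=\lceil h_k/p_k\rceil .
\]
Here $a$ is a constant large enough that Theorem \ref{two}, applied with $\eps_1$ and
$p_1$, gives $|H|\le2^{t/8}=h_1$. Since $2^k\le t_k$,
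\begin{equation}\label{small}
1/p_k,\ 1/p_{k+1},\ 1/\eps_{k+1}=O(t_k^2)=O(\log^2t_{k+1}).
\end{equation}
In particular $m_k\le t_{k+1}^{1/4}$.

For each $k\le r$, partition $[n]$ into $m_k$ parts of size at most $2n/m_k$, and let
$\cB_k$ consist of the unions of at most $h_k$ parts. Members of $\cB_k$ have size at
most $2p_kn$, and every set of size at most $h_k$ lies in one of them. Let
$\cF_k=\{B_1\cup\dots\cup B_k:B_i\in\cB_i\}$. Then
\begin{equation}\label{count}
\log|\cF_k|\le m_1+\dots+m_k\le2t_{k+1}^{1/4}.
\end{equation}

\mn
\emph{Claim A.} If $1\le k\le r$ and $f$ is a $k$-round protocol, then there are
$c\in\{0,1\}$ and $F\in\cF_k$ such that, with $R=R_{p_1+\dots+p_k}$,
\[
\E J^c_{F\cup R}(f)\ge1-(\eps_1+\dots+\eps_k).
\]

\mn
\emph{Proof.} For $k=1$ this is Theorem \ref{two}. Suppose it holds for some $k<r$, and
let $f$ have $k+1$ rounds. For $y\in A^n$ let $g(y)\in\{0,1\}\times\cF_k$ be a pair
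supplied by the claim for $f(y,\cdot)$. Apply Theorem \ref{many} to $g$, with
$M=2|\cF_k|$, $\eps_{k+1}$ and $p_{k+1}$. This gives a value $(c,F)$ and a set $H$, and
by \eqref{small} and \eqref{count} we have $|H|\le\exp[O(t_{k+1}^{1/2})]\le h_{k+1}$.

Let $R=R_{p_1+\dots+p_k}$ and $R'=R_{p_{k+1}}$ be independent. With probability at
least $1-\eps_{k+1}$ over $x$ and $R'$, there is a $y\equiv x$ off $H\cup R'$ with
$g(y)=(c,F)$. We may choose this $y$ without looking at $R$, so \eqref{rec} gives
\[
\E J^c_{F\cup H\cup R\cup R'}(f)\ge(1-\eps_{k+1})(1-\eps_1-\dots-\eps_k).
\]
Finally, $F\cup H$ lies in a member of $\cF_{k+1}$, and $R\cup R'$ can be coupled to lie
in $R_{p_1+\dots+p_{k+1}}$.\qed

\medskip
Take $k=r$ in Claim A. Then $|F|\le2pn$, $\E|R|<pn$ and
$\E[1-J^c_{F\cup R}(f)]<\eps/2$. By Markov's inequality, some $R$ has both $|R|\le2pn$
and $J^c_{F\cup R}(f)\ge1-\eps$. Hence $s_\eps(n,r)\le4a^2n/t^2$.\qed

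\mn
\emph{Proof of Theorem} \ref{main}, \emph{lower bound.}
We run Feige's lightest bin protocol \cite{Fe} for $r-1$ rounds and finish with
Theorem \ref{al}. This combination is standard, and we give the details only to check
uniformity in $r$. Let $\eta=(1/2-\eps)/3$, take $b$ from Theorem \ref{al}, and assume
for now that $t$ is at least a large constant $t_0$. Write $n_k=\log^{(k)}n$.

The first committee is $[n]$, of size $m_0=n$. In round $k<r$, each member of the current
committee picks one of $B_k=\lceil m_{k-1}/n_k^4\rceil$ bins uniformly. The occupants
of the least occupied bin, padded by a fixed rule to size
$m_k=\lfloor m_{k-1}/B_k\rfloor$, form the next committee. Inductively
$n_k^4/3\le m_k\le n_k^4$ and $B_k\le2^{4n_k}$. In round $r$ the committee evaluates the
function of Theorem \ref{al} on one bit from each member. (We take $|A|$ divisible by
$2$ and by all the $B_k$.)

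Suppose that at most half of the committee entering round $k$ lies in $S$. The number
of honest players in a given bin is binomial with mean at least $n_k^4/4$. By Chernoff's
inequality, with probability at least $1-2^{4n_k}\exp[-n_k^2/8]\ge1-1/n_k$ every bin
receives at least $1-1/n_k$ times this mean. In that case the proportion of the
committee lying in $S$ grows by at most $1/n_k$.

Now $\sum_{1\le k<r}1/n_k\le2^{1-t}$ and $\log m_{r-1}\le4t$. So if $|S|\le bn/(32t^2)$,
then with probability at least $1-2^{1-t}$ the final proportion is at most
$b/\log^2m_{r-1}$. Hence $J^c_S\le1/2+\eta+2^{1-t}<1-\eps$ for both values of $c$.

If $t<t_0\le\log n$, use only the first $r'$ rounds, where $r'$ is largest with
$\log^{(r')}n\ge t_0$. This gives $s_\eps(n,r)=\Omega(n)$. If $\log n<t_0$, it is enough
that $s_\eps(n,r)\ge1$.\qed

\section{Many values}

An \emph{assignment} $z$ gives values to the coordinates in a set $\dom z\sub[n]$. We
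write $|z|=|\dom z|$, $z\circ x$ for $x$ overwritten by $z$, and $f_z(x)=f(z\circ x)$.
We use $x^{i\to a}$ for $x$ with its $i$th coordinate set to $a$.

On a finite product probability space $Y^n$, let $\E_T$ denote averaging over the
coordinates in $T$, and put $L_iv=v-\E_{\{i\}}v$ and $L_T=\prod_{i\in T}L_i$. Let
$v=\sum_Sv_S$ be the orthogonal (Efron--Stein) decomposition, so that
$L_Tv=\sum_{S\supseteq T}v_S$, and let $v^{\le d}=\sum_{|S|\le d}v_S$.

\begin{lemma}\label{global}
If $u:Y^n\to\{0,1\}$ satisfies $\E[u\mid y_T]\le\delta$ for all $|T|\le d$ and all
$y_T$, then $\|u^{\le d}\|_2^2\le6^d\delta^{1/3}\,\E u$.
\end{lemma}

\mn
\emph{Proof.} Let $Nw=\sum_S2^{-|S|}w_S$. We first show, by induction on $n$, that for
$w$ with values in any Euclidean space,
\begin{equation}\label{four}
\E|Nw|^4\le\sum_T\E\big[(\E_{[n]\sm T}|L_Tw|^2)^2\big].
\end{equation}
The case $n=0$ is trivial. Let $N'$ be the corresponding operator on the first $n-1$
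coordinates. Then $Nw=a+b/2$, where $a=\E_{\{n\}}N'w$ and $b=L_nN'w$. Expanding, and using
$\E_{\{n\}}b=0$ and $2|a||b|^3\le|a|^2|b|^2+|b|^4$, we get
\begin{align*}
\E_{\{n\}}|a+b/2|^4&\le(|a|^2+\E_{\{n\}}|b|^2)^2+\E_{\{n\}}|b|^4\\
&=(\E_{\{n\}}|N'w|^2)^2+\E_{\{n\}}|N'L_nw|^4.
\end{align*}
For the first term, apply the induction hypothesis to $w$, viewed as a function of $n-1$
variables with values in the $L^2$ space of the last one. For the second, apply it to
$L_nw$ with $y_n$ fixed. These give the terms of \eqref{four} with $n\notin T$ and
$n\in T$ respectively.

Now let $v=u^{\le d}$ and $w=\sum_{|S|\le d}2^{|S|}u_S$, so that $Nw=v$. Only sets with
$|T|\le d$ contribute to \eqref{four}. For these,
$(L_Tu)^2\le2^d\sum_{U\sub T}\E_Uu$. Also, for fixed $y_T$ the functions $u_S$ with
$S\supseteq T$ are orthogonal. Therefore
\[
\E_{[n]\sm T}(L_Tw)^2\le4^d\,\E_{[n]\sm T}(L_Tu)^2\le16^d\delta .
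\]
Since $\sum_T\|L_Tw\|_2^2\le8^d\|v\|_2^2$, \eqref{four} gives
$\|v\|_4^4\le128^d\delta\|v\|_2^2$. Combining this with
$\|v\|_2^2=\langle u,v\rangle\le(\E u)^{3/4}\|v\|_4$ proves the lemma.\qed

\mn
\emph{Proof of Theorem} \ref{many}. Set
\[
K=\frac{2\ln M}{p},\quad d=\Big\lceil\frac{2K}{\eps}\Big\rceil,\quad
\delta=(6^dd)^{-3},\quad \ell=\Big\lceil\frac{2\ln M}{\delta}\Big\rceil,\quad
\lambda=\frac{\delta(p/2)^{d+1}}{8(d+1)},
\]
and $q_j=(1+j/\ell)p/2$ for $0\le j\le\ell$. Choose an assignment $z$ minimizing
\begin{equation}\label{pot}
\lambda|z|+\sum_{c\in[M]}\sum_{j=0}^{\ell}\E J^c_{R_{q_j}}(f_z).
\end{equation}
Comparison with the empty assignment gives
$|z|\le M(\ell+1)/\lambda=\exp[O(d\log(1/p))]$, so $H=\dom z$ has the required size. Put
$\vp_c(q)=\E J^c_{R_q}(f_z)$. As $J^c_{H\cup S}(f)\ge J^c_S(f_z)$, it is enough to find a
$c$ with $\vp_c(p)\ge1-\eps$.

Let $Y=A\cup\{*\}$, with the measure giving mass $q$ to $*$ and spreading the rest
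uniformly on $A$. Write $\E^q$ for expectation on $Y^n$. Let $F_c(y)=1$ if the $*$'s in
$y$ can be replaced by letters so that $f_z$ takes the value $c$, and $F_c(y)=0$
otherwise. Then $\vp_c(q)=\E^qF_c$. Changing a letter to $*$ cannot decrease $F_c$. So
$\vp_c(q)$ is increasing in $q$, and so is
\[
a_{c,q}(w)=\E^q[F_c\mid y_T=w]\qquad(T\sub[n],\ w\in Y^T).
\]

\mn
\emph{Claim B.} If $|T|\le d+1$, then for all $c$, $j$ and $w\in Y^T$,
\[
|a_{c,q_j}(w)-\vp_c(q_j)|\le\delta/4 .
\]

\mn
\emph{Proof.} Since $F_c$ ignores the coordinates in $H$, we may assume
$T\cap H=\emptyset$. We suppress the indices $c$ and $j$, and use $\sum$ for summation
over both. Let $a^*$ be the value of $a$ at $(*,\dots,*)$, and let $\bar a$ be the
average of $a$ over $A^T$.

For $w\in A^T$, the number $a(w)$ is the term of \eqref{pot} belonging to the assignment
$z\cup w$. So by minimality
\begin{equation}\label{min}
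\sum(\vp-a(w))\le\lambda|T|\qquad(w\in A^T),
\end{equation}
and averaging gives $\sum(\vp-\bar a)\le\lambda|T|$.

On the other hand, given any pattern of $*$'s in $T$, the conditional mean of $F_c$ is at
least $\bar a$. Hence $\vp-\bar a\ge(p/2)^{|T|}(a^*-\bar a)\ge0$. It follows that
\[
\sum(a^*-\vp)\le\sum(a^*-\bar a)\le\lambda|T|(2/p)^{|T|}.
\]
Adding \eqref{min} gives $\sum(a^*-a(w))\le\delta/4$ for each $w\in A^T$. Every term of
this sum is nonnegative, so each is at most $\delta/4$. The claim follows, because $\vp$
and all values of $a$ on $Y^T$ lie between $\min_{A^T}a$ and $a^*$.\qed

\medskip
Now fix a $c$ with $\vp_c(0)\ge1/M$, and drop it from the notation. There is a $j<\ell$
with $\ln\vp(q_{j+1})-\ln\vp(q_j)\le(\ln M)/\ell$. For this $j$ we have
$\vp(q_{j+1})-\vp(q_j)\le\delta/2$, and by the mean value theorem some
$q\in[q_j,q_{j+1}]$ has
\[
\vp'(q)\le K\vp(q).
\]
From now on we work with this $q$. By Claim B and monotonicity in $q$, the values
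$a_q(w)$ with $|T|\le d+1$ all lie in the interval
$[\vp(q_j)-\delta/4,\ \vp(q_{j+1})+\delta/4]$, which has length at most $\delta$.

Let $u_i(y)=F(y^{i\to*})-F(y)\in\{0,1\}$. A conditional expectation of $u_i$ given at most
$d$ coordinates is an average of differences of values of $a_q$. So $u_i$ satisfies the
hypothesis of Lemma \ref{global}. Moreover $L_iF=-L_iu_i$, and differentiating the product
measure gives $\vp'(q)=(1-q)^{-1}\sum_i\E^qu_i$. Therefore
\begin{align*}
\vp(q)(1-\vp(q))=\sum_{S\ne\emptyset}\|F_S\|_2^2
&\le\sum_i\Big(\|(L_iF)^{\le d}\|_2^2+\frac1d\|L_iF\|_2^2\Big)\\
&\le\Big(6^d\delta^{1/3}+\frac1d\Big)\sum_i\E^qu_i
\le\frac2d\,\vp'(q)\le\eps\,\vp(q).
\end{align*}
Thus $\vp(p)\ge\vp(q)\ge1-\eps$.\qed

\section{Two values}\label{s:two}

Let $Q=\{\pm1\}^N$, with uniform measure $\mu$. For $u:Q\to\mathbb R$ put
\[
\partial_ju(x)=\tfrac12\big(u(x^{j\to1})-u(x^{j\to-1})\big),\qquad
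\cE(u)=\sum_j\|\partial_ju\|_2^2=\sum_S|S|\hat u(S)^2 .
\]
We write $D(\nu\|\sigma)$ for relative entropy (with natural logarithms) and
$\Ent_\nu(\phi^2)=\E_\nu[\phi^2\ln(\phi^2/\E_\nu\phi^2)]$. Besides the chain rule we need
two standard facts. First, $\E_\nu\Phi\le D(\nu\|\sigma)+\ln\E_\sigma e^{\Phi}$ for any
function $\Phi$. Second, for laws on $\{\pm1\}$ with means $a$ and $a'$,
\begin{equation}\label{chi}
D\le(a-a')^2/(1-a'^2).
\end{equation}

For $L\ge2$, let $\cG_L$ be the set of $G:Q\to[0,1]$ with
$\sum_j|\partial_jG(x)|\le e^L$ for every $x$. The next lemma says that a function of low
energy cannot concentrate on a set that is sparse in every large subcube.

\begin{lemma}\label{core}
Suppose $G\in\cG_L$ has average at most $\gamma$ on each subcube of codimension at most
$e^{8L}$. Then for every $u:Q\to\mathbb R$,
\[
\E[u^2G]\le104L^{-2}\cE(u)+(e^{-L}+e^L\gamma)\,\E u^2 .
\]
\end{lemma}

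\mn
\emph{Remark.} The usual log-Sobolev inequality gives a bound of this kind with $L^{-1}$
in place of $L^{-2}$. The extra factor is the source of the square root in Theorem
\ref{two}.

\mn
\emph{Proof.} We may assume $\E u^2=1$. Let $Z$ be a subcube, with uniform measure $\mu_Z$
and set of free coordinates $V$, and let $\nu$ be a probability measure on $Z$. Write
$x_{-j}$ for the coordinates other than $j$, and put
\[
b_j=\E_\nu[x_j\mid x_{-j}]\quad(j\in V),\qquad \cI(\nu)=\sum_{j\in V}\E_\nu b_j^2 .
\]
We have
\begin{equation}\label{DI}
D(\nu\|\mu_Z)\le\cI(\nu)\qquad\text{and}\qquad\cI(u^2\mu)\le4\cE(u).
\end{equation}
The first inequality follows from the chain rule, \eqref{chi} and Jensen's inequality. The
second follows by applying $(a^2-a'^2)^2\le2(a^2+a'^2)(a-a')^2$ to the values $a,a'$ of $u$
on each edge.

Set $\beta=L^2/26$, $\delta=e^{-3L}$ and $\lambda=e^{-7L}/2$. Fix a pair $(Z,\nu)$
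maximizing
\[
\Psi(Z,\nu)=\beta\,\E_\nu G+\tfrac12D(\nu\|\mu_Z)-\cI(\nu)-\lambda\operatorname{codim}Z .
\]
Such a pair exists by compactness. Since $\Psi(Q,\mu)\ge0$, \eqref{DI} gives
$\operatorname{codim}Z\le\beta/\lambda\le e^{8L}$, so $\E_{\mu_Z}G\le\gamma$. We will show that
\begin{equation}\label{goal}
\E_\nu G\le13L^{-2}\cI(\nu)+e^{-L}+e^L\gamma .
\end{equation}
This suffices, since \eqref{DI} and \eqref{goal} give
\[
\beta\,\E[u^2G]-4\cE(u)\le\Psi(Q,u^2\mu)\le\Psi(Z,\nu)\le\beta(e^{-L}+e^L\gamma).
\]

\mn
\emph{Claim C.} For each $j\in V$ we have $\E_\nu b_j^2\le2\lambda$, and for each
$\phi\ge0$ on $Z$,
\begin{equation}\label{lsi}
\Ent_\nu(\phi^2)\le8\sum_{j\in V}\E_\nu\Var_\nu(\phi\mid x_{-j}).
\end{equation}

\mn
\emph{Proof.} Condition $(Z,\nu)$ on $x_j$, chosen according to $\nu$. On average this leaves
$\E_\nu G$ unchanged, lowers $\cI$ by $\E_\nu b_j^2$, and lowers $D$ by at most
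$(\E_\nu x_j)^2\le\E_\nu b_j^2$. Maximality therefore gives
$\frac12\E_\nu b_j^2-\lambda\le0$.

For \eqref{lsi} we may assume $\E_\nu\phi^2=1$. For any probability measure $\nu'\ll\nu$, with
conditional means $b_j'$, we have the identity
\[
\Psi(Z,\nu')=\ell(\nu')+\tfrac12D(\nu'\|\nu)-\sum_j\E_{\nu'}(b_j'-b_j)^2,
\]
where $\ell$ is the affine functional
\[
\ell(\nu')=\E_{\nu'}\Big[\beta G+\tfrac12\ln\frac{d\nu}{d\mu_Z}
-\sum_j(2b_jx_j-b_j^2)\Big]-\lambda\operatorname{codim}Z .
\]
The measure $(1-s)\nu+s\nu'$ is a probability measure for small $s$ of either sign, and for it
the last two terms of the identity are $O(s^2)$. So maximality forces
$\ell(\nu')=\ell(\nu)=\Psi(Z,\nu)$. Using maximality again,
\[
D(\nu'\|\nu)\le2\sum_j\E_{\nu'}(b_j'-b_j)^2 .
\]
Take $\nu'=\phi^2\nu$, so that the left side is $\Ent_\nu(\phi^2)$. Given $x_{-j}$, let
$\alpha_\pm$ be the conditional $\nu$-probabilities of $x_j=\pm1$, let $\phi_\pm$ be the
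corresponding values of $\phi$, and let $m=\alpha_+\phi_+^2+\alpha_-\phi_-^2$. If $m>0$, then
\[
m(b_j'-b_j)^2=\frac{4\alpha_+^2\alpha_-^2(\phi_+^2-\phi_-^2)^2}{m}
\le4\alpha_+\alpha_-(\phi_+-\phi_-)^2=4\Var_\nu(\phi\mid x_{-j}),
\]
because $\alpha_+\alpha_-(\phi_++\phi_-)^2\le m$ by Cauchy--Schwarz. Averaging over $x_{-j}$
gives \eqref{lsi}.\qed

\medskip
For $j\in V$ let $c_j=|b_j|\mathbf 1_{\{|b_j|>\delta\}}$. Let
\[
w_j(t)=\E_R\,\E_\nu\big(\E_\nu[c_j\mid x_R]\big)^2,
\]
where $R$ contains each element of $V$ independently with probability $t$.

\mn
\emph{Claim D.} $\displaystyle\int_0^1w_j(t)\,dt\le9L^{-1}\E_\nu b_j^2$.

\mn
\emph{Proof.} Write $\phi_R=\E_\nu[c_j\mid x_R]$, and take all norms with respect to $\nu$.
Differentiating in $t$ and using \eqref{lsi},
\begin{align*}
w_j'(t)&=\frac1t\,\E_R\sum_{i\in R}\E_\nu\Var_\nu(\phi_R\mid x_{R\sm\{i\}})\\
&\ge\E_R\sum_{i\in V}\E_\nu\Var_\nu(\phi_R\mid x_{-i})
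\ \ge\ \tfrac18\,\E_R\Ent_\nu(\phi_R^2).
\end{align*}
For any $\phi\ge0$, Jensen's inequality and $\ln y\ge-1/y$ give
\[
\Ent_\nu(\phi^2)\ge\|\phi\|_2^2\ln\big(\|\phi\|_2^2/\|\phi\|_1^2\big)
\ge L\|\phi\|_2^2-e^L\|\phi\|_1^2 .
\]
Hence $8w_j'\ge Lw_j-e^L\|c_j\|_1^2$, and so
$L\int_0^1w_j\le8\|c_j\|_2^2+e^L\|c_j\|_1^2$. Here $\|c_j\|_2^2\le\E_\nu b_j^2$. By Claim C,
\[
e^L\|c_j\|_1^2\le e^L\delta^{-2}(\E_\nu b_j^2)^2\le2\lambda e^{7L}\,\E_\nu b_j^2=\E_\nu b_j^2 ,
\]
and the claim follows.\qed

\medskip
We now compare $\nu$ with a nearly uniform measure. Give the elements of $V$ independent
uniform times $t_j\in[0,1]$, and let $P(t)=\{i:t_i<t\}$ and $P_j=P(t_j)$. Given the times,
define a measure $\sigma$ on $Z$ by generating the coordinates in order of time. The
conditional mean of $x_j$ is
\[
\E_\nu\big[b_j\mathbf 1_{\{|b_j|\le\delta\}}\mid x_{P_j}\big]
\]
if $t_j\le1-1/L$ and $x_{P_j}$ has positive $\nu$-probability, and is $0$ otherwise.

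Under $\nu$ the corresponding conditional mean is $\E_\nu[b_j\mid x_{P_j}]$. For
$t_j\le1-1/L$ the two means differ by at most $\E_\nu[c_j\mid x_{P_j}]$. Given $t_j=t$, the
mean square of this last quantity is at most $w_j(t)$. Writing $\bar\E$ for the average over
the times, the chain rule, \eqref{chi} and Claim D give
\begin{equation}\label{ent}
\bar\E D(\nu\|\sigma)\le\sum_{j\in V}\Big(\frac43\int_0^1w_j(t)\,dt+\frac1L\E_\nu b_j^2\Big)
\le\frac{13}{L}\,\cI(\nu).
\end{equation}

Next, let $\Gamma_j(P,x)$ be the average of $|\partial_jG|$ over the points of $Z$ agreeing with
$x$ on $P$. Then $\sum_j\Gamma_j(P,x)\le e^L$. All conditional means under $\sigma$ are at most
$\delta$ in absolute value, so revealing the coordinates one at a time gives
\[
\E_\sigma G-\E_{\mu_Z}G\le\delta\sum_j\mathbf 1_{\{t_j\le1-1/L\}}\E_\sigma\Gamma_j(P_j,x).
\]
The pair $(P(t),x_{P(t)})$ has the same law given $t_j=t$ as given $t_j>t$. For $t\le1-1/L$
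the latter event has probability at least $1/L$. Therefore
\begin{equation}\label{tilt}
\bar\E\,\E_\sigma G\le\gamma+\delta L\int_0^1\bar\E\,\E_\sigma\sum_j\Gamma_j(P(t),x)\,dt
\le\gamma+Le^{-2L}.
\end{equation}
Finally,
\[
L\,\E_\nu G\le D(\nu\|\sigma)+\ln\E_\sigma e^{LG}\le D(\nu\|\sigma)+e^L\E_\sigma G .
\]
Averaging over the times and inserting \eqref{ent} and \eqref{tilt} gives \eqref{goal}, and
with it Lemma \ref{core}.\qed

\mn
\emph{Proof of Theorem} \ref{two}.
We may assume that $A$ is ordered and $f$ is increasing, by the usual compression
\cite{BL,F04,CG}. Indeed, rearrange every line in direction $i$ to be increasing, for
$i=1,\dots,n$ in turn; the result is increasing. If $i\in S$, the $i$th step does not change
$J^c_S$. If $i\notin S$, fix the coordinates outside $S\cup\{i\}$. The values of $x_i$ from
which $S$ can reach $c$ then form a union of sets, and the step replaces these by nested sets
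of the same sizes. So no $J_S^c$ increases.

Identifying the letters with consecutive intervals of equal length, we regard $f$ as an
increasing step function on $[0,1]^n$. Set
\[
\eta=\eps^2/200,\qquad\kappa=\lceil4\ln(2/\eps)\rceil,\qquad q=p/\kappa,\qquad
L=\frac{11}{\eta\sqrt q}.
\]

Call an increasing Borel function $g:[0,1]^n\to[0,1]$ \emph{tame} if
\[
\sum_i\big(g(x^{i\to1})-g(x^{i\to0})\big)\le1/q\qquad\text{for all }x .
\]
Tameness is preserved by averaging and by the operations $g\mapsto g_z$.

Given $x$, form $\tilde x$ as follows. Choose $\theta$ uniformly from $[0,1]$. Then replace each
coordinate in $R_q$, independently, by $1$ with probability $\theta$ and by $0$ otherwise. The
function $F(x)=\E f(\tilde x)$ is tame. To see this, let
$\Delta_i=f(\tilde x^{i\to1})-f(\tilde x^{i\to0})$. Then
$\frac{d}{d\theta}\E[f(\tilde x)\mid\theta]=q\sum_i\E[\Delta_i\mid\theta]$, so
$\sum_i\E\Delta_i\le1/q$, while $F(x^{i\to1})-F(x^{i\to0})=(1-q)\E\Delta_i$.

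Let $m=\lceil\log(1/(\eta q))\rceil$ and $W=\{0,2^{-m},\dots,1-2^{-m}\}$. Using binary digits,
identify $W^n$ with the cube $Q$ of dimension $N=mn$. Let $\lfloor x\rfloor$ be $x$ rounded down
to $W^n$. Every tame $g$ satisfies
\begin{equation}\label{tame}
\max_Q\sum_j|\partial_jg|\le\frac mq,\qquad
\sum_j\E_\mu|\partial_jg|\le\frac1q,\qquad
\int_{[0,1]^n}|g(x)-g(\lfloor x\rfloor)|\,dx\le\eta .
\end{equation}
The first bound is immediate. For the second, fix all players but $i$, and let
$\omega=g(x^{i\to1})-g(x^{i\to0})$. If $j$ is the $k$th digit of player $i$, then by monotonicity
the average of $|\partial_jg|$ over $x_i\in W$ is at most $2^{-k}\omega$. For the third, round
each coordinate independently with probability $s$. Rounding $x_i$ alone lowers the average of
$g$ over $x_i$ by at most $2^{-m}\omega$. So the derivative in $s$ of the mean of $g$ has
absolute value at most $2^{-m}/q\le\eta$.

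From now on assignments take values in $W$. Put $k=e^{8L}+1$ and $K=\lceil e^{6L}\rceil$. Let
$\cC$ be the convex hull of the functions $F_z$ with $|z|\le k^2K^3+kK$. Its members are tame.

\mn
\emph{Claim E.} Some $h\in\cC$ has $\Var_\mu(h)\le2\eta$.

\medskip
We first check that this implies the theorem. Write $h=\E_zF_z$ for a random assignment $z$, and
let $a=\E_\mu h$. Take $c=1$ if $a\ge1/2$, and $c=0$ otherwise. By Claim E and \eqref{tame},
$\int|h(x)-a|\,dx\le\sqrt{2\eta}+\eta\le\eps/8$. So $|h(x)-a|\le1/4$ for all $x$ outside a set of
measure at most $\eps/2$.

Now $h(x)$ is the probability that $f$ equals $1$ at a random point agreeing with $x$ off
$\dom z\cup R_q$. So for each nonexceptional $x$, the coalition $\dom z\cup R_q$ can reach $c$
with probability at least $1/4$. The union of $\kappa$ independent copies of this coalition
therefore fails with overall probability at most $\eps/2+(3/4)^\kappa\le\eps$. The union of the
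copies of $R_q$ can be coupled to lie in $R_p$. By averaging we can fix the copies of $z$, and we
let $H$ be the union of their domains. Then $|H|\le\kappa e^{O(L)}\le\exp[C_\eps/\sqrt p\,]$, as
required.

\mn
\emph{Proof of Claim E.} Choose $h\in\cC$ of least variance. By convexity,
$\Var_\mu(h)\le\Cov_\mu(h,g)$ for all $g\in\cC$, so it is enough to find a $g$ with small
covariance. Put
\[
h_j=\sum_{S\ni j}\frac{\hat h(S)}{|S|}\prod_{i\in S\sm\{j\}}x_i .
\]
By Parseval's identity,
\begin{equation}\label{hj}
\Cov_\mu(h,g)=\sum_j\E[h_j\,\partial_jg],\qquad\sum_j\E h_j^2\le1,\qquad\sum_j\cE(h_j)\le1 .
\end{equation}

Consider the pairs $(j,z)$ in which $j$ is a digit, $|z|\le k$, and $\dom z$ contains the player
owning $j$. For any $j$, each subcube of codimension at most $e^{8L}$ splits into subcubes given
by such assignments $z$. So Lemma \ref{core} and \eqref{hj} give, for all
$G_1,\dots,G_N\in\cG_L$,
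\[
\sum_j\E[h_j^2G_j]\le104L^{-2}+e^{-L}+e^L\max_{(j,z)}\E_\mu G_j(z\circ x).
\]
The set $\cG_L^N$ is convex and compact. By the minimax theorem, there is a single distribution
$\Lambda$ on the pairs such that, for all $G_1,\dots,G_N\in\cG_L$,
\begin{equation}\label{mm}
\sum_j\E[h_j^2G_j]\le104L^{-2}+e^{-L}+e^L\,\E_{(j,z)\sim\Lambda}\E_\mu G_j(z\circ x).
\end{equation}

We construct $g$ by writing in so many samples from $\Lambda$ that one more makes little
difference. Draw $(j,z)$ from $\Lambda$, and let $\zeta$ be either $z$ or $z$ with digit $j$
flipped, with equal probabilities. Let $\pi_i=\Pr(i\in\dom\zeta)$ and
$B=\{i:\pi_i\ge1/(kK^3)\}$. Since $\sum\pi_i\le k$, we have $|B|\le k^2K^3$. Let $0_B$ assign $0$
to the players in $B$, let $\zeta_1,\dots,\zeta_K$ be independent copies of $\zeta$, and define
\[
g(x)=\E F(0_B\circ\zeta_1\circ\dots\circ\zeta_{K-1}\circ x).
\]
Then $g\in\cC$.

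Fix $x\in Q$. Let $X=F(0_B\circ\zeta_1\circ\dots\circ\zeta_K\circ x)$ if the sets
$\dom\zeta_i\sm B$ are pairwise disjoint, and let $X=0$ otherwise. The second case has probability
at most $\binom K2\sum_{i\notin B}\pi_i^2\le1/(2K)$. The variable $X$ is a symmetric function of
$\zeta_1,\dots,\zeta_K$ with values in $[0,1]$. The $K$ variables $\E[X\mid\zeta_i]-\E X$ are
projections of $X$ on mutually orthogonal subspaces, so each has variance at most $1/(4K)$. Hence
\[
\E_\zeta|g(\zeta\circ x)-\E X|\le\frac1{2K}+\frac1{2\sqrt K}\le e^{-3L}.
\]
By the definition of $\zeta$ and the triangle inequality, it follows that
\begin{equation}\label{flood}
\E_{(j,z)\sim\Lambda}|\partial_jg(z\circ x)|\le e^{-3L}\qquad\text{for every }x\in Q .
\end{equation}

Let $\tau=\eta^2q$ and $G_j=\min\{1,|\partial_jg|/\tau\}$. By \eqref{tame},
\[
\sum_i|\partial_iG_j|\le\frac{m}{q\tau}\le\frac{2}{(\eta q)^3}\le\frac{L^6}{720}\le e^L .
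\]
So $G_j\in\cG_L$, and also $1/\tau\le e^L$. Now \eqref{mm} and \eqref{flood} give
\[
\sum_j\E[h_j^2G_j]\le104L^{-2}+2e^{-L}\le106L^{-2}.
\]
Split the first sum in \eqref{hj} according to whether $|\partial_jg|\ge\tau$, and apply
Cauchy--Schwarz to each part. With \eqref{hj} and \eqref{tame} this gives
\begin{align*}
\Cov_\mu(h,g)&\le\Big(\sum_j\E[h_j^2G_j]\Big)^{1/2}\Big(\sum_j\E(\partial_jg)^2\Big)^{1/2}
+\Big(\tau\sum_j\E|\partial_jg|\Big)^{1/2}\\
&\le\frac{\sqrt{106}}{L\sqrt q}+\sqrt{\tau/q}\le2\eta .
\end{align*}
This proves Claim E and Theorem \ref{two}.\qed

\end{document}
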